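# Unique continuation for the Neumann problem on Dini domains, and nodal sets of Neumann eigenfunctions on C¹ domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove boundary doubling and strong unique continuation for the Neumann and Robin problems on $C^{1,\mathrm{Dini}}$ domains in every dimension. We also prove the sharp bound $C\sqrt\lambda$ for the nodal measure of Neumann eigenfunctions on $C^1$ domains. In dimensions three and higher, previous versions of both results assumed a $C^{1,1}$ boundary. The main tool is a Carleman estimate with Neumann data on Lipschitz graphs of small slope.

## 1. Introduction

### Previous results

For the Dirichlet problem, boundary doubling on $C^{1,\mathrm{Dini}}$ domains is due to Adolfsson–Escauriaza [AE] and Kukavica–Nyström [KN]. Kenig–Zhao [KZ] estimated the singular set on these domains. On $C^1$ domains, Tolsa [T] proved uniqueness from boundary sets of positive measure, and Logunov–Malinnikova–Nadirashvili–Nazarov [LMNN] proved Yau's upper bound for nodal sets.

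For the Neumann and Robin problems, the best results in general dimension require a $C^{1,1}$ boundary.

- Doubling and strong unique continuation were proved in [AE], and extended by Li–Wang [LW] and Li [Li]. The boundary zero set then has Hausdorff dimension at most $d-2$ [Li].
- The nodal bound $C\sqrt\lambda$ is due to Donnelly–Fefferman [DF2] for analytic boundaries, and to Chen–Yang [CY] and Fazliani [F] for $C^{1,1}$ boundaries. Liu–Tian–Yang [LTY] recently proved it on $C^{1,1}$ domains uniformly in a constant positive Robin parameter.

The usual method flattens the boundary and reflects. On a $C^{1,\alpha}$ domain this produces Hölder coefficients, for which unique continuation fails in general when $d\ge3$; the threshold is essentially log-Lipschitz [J]. Cai–Zhu–Zhuge [CZZ] treated planar $C^{1,\alpha}$ and convex domains using stream functions. They note that no monotonicity formula or Carleman estimate is known for the Neumann problem below $C^{1,1}$, and they leave higher dimensions open.

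### New results

Let $d\ge2$. Write $L=\operatorname{div}(A\nabla)$, where $A$ is symmetric, uniformly elliptic and Lipschitz. Solutions are real and of class $H^1$. The statement "$Lu=f$, $\partial_\nu u=g$" means that $f,g$ are square integrable and
$$\int_\Omega A\nabla u\cdot\nabla\psi=-\int_\Omega f\psi+\int_{\partial\Omega}g\psi$$
for test functions that need not vanish on $\partial\Omega$. Put $I(x,r)=\|u\|_{L^2(\Omega\cap B(x,r))}$.

Suppose that in a ball of fixed radius about each boundary point, in orthonormal coordinates centered there, $\Omega$ is the region $x_d>\varphi(x')$. We say that $\Omega$ has *local Lipschitz constant* $\theta$ if $|\nabla\varphi|\le\theta$. A bounded $C^1$ domain has this property for every $\theta>0$. We say that $\Omega$ is $C^{1,\mathrm{Dini}}$ if $|\nabla\varphi(x')|\le\omega(|x'|)$ for a fixed nondecreasing $\omega$ with $\int_0^1\omega(r)\,dr/r<\infty$. This includes all bounded $C^{1,\alpha}$ domains.

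**Theorem 1.** Let $\Omega\subset\mathbb R^d$ be $C^{1,\mathrm{Dini}}$ and let $M\ge0$. There are $R_0,c,C>0$, depending only on $\Omega$, $M$ and the bounds for $A$, with the following property. Let $x_0\in\partial\Omega$ and $R\le R_0$, and let $u\not\equiv0$ satisfy
$$|Lu|\le M(|u|+|\nabla u|)\ \text{ in }\Omega\cap B(x_0,R),\qquad |\partial_\nu u|\le M|u|\ \text{ on }\partial\Omega\cap B(x_0,R).$$
Then
$$\log\frac{I(x_0,2r)}{I(x_0,r)}\le C\Big(1+\log\frac{I(x_0,R)}{I(x_0,cR)}\Big)\qquad(0<r\le R/2).$$
In particular, $u$ cannot vanish to infinite order at $x_0$.

**Theorem 2.** For each $n\ge2$ there is $\theta_n>0$ with the following property. Let $\Omega\subset\mathbb R^n$ be a bounded connected domain with local Lipschitz constant $\theta_n$, for example a $C^1$ domain. Let $\gamma\in L^\infty(\partial\Omega)$ and $\lambda\ge0$. If $u\not\equiv0$ solves $-\Delta u=\lambda u$ with $\partial_\nu u+\gamma u=0$, then
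$$\mathcal H^{n-1}(\{u=0\}\cap\Omega)\le C(1+\sqrt\lambda),\qquad C=C(\Omega,\|\gamma\|_\infty).$$

The order $\sqrt\lambda$ is sharp, since the matching lower bound is known for large $\lambda$ (see [LMNN, §1]).

**Theorem 3.** Let $E$ be a compact subset of $\{u=0\}\cap\partial\Omega\cap B(x_0,R)$.

(a) In the setting of Theorem 1, $E$ has upper Minkowski dimension at most $d-2$.

(b) Suppose instead that $\Omega$ has a sufficiently small local Lipschitz constant, depending only on $d$. Let $u\not\equiv0$ be harmonic in the connected set $\Omega\cap B(x_0,R)$, with $|\partial_\nu u|\le M|u|$. Then $E$ has upper Minkowski dimension at most $d-1-c_d$, where $c_d>0$.

We do not treat large Lipschitz constants, the unbounded potentials of [Li], or the uniformity in the Robin parameter of [LTY].

### Method

We start from the idea underlying [KZ], which goes back to [AE, KN]. At scale $r$, one moves the center into the domain by a multiple of $r\omega(r)$ and sums the resulting errors using the Dini condition. For Dirichlet data this makes the boundary term in the Rellich identity positive. For Neumann data the corresponding term has the wrong sign.

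We use the shift differently, by making the shifted center the pole of a Carleman weight. This weight grows by a large fixed factor across a thin boundary layer. Inside the layer we prove an estimate with an essentially unshifted weight. Away from the boundary we prove one with the shifted weight. The difference between the weights lets us absorb both cutoff errors. For smooth boundaries, the usefulness of inward-increasing weights in the Neumann problem is known from Lebeau–Robbiano [LR].

### Standard results used

**(S1)** A solution of $|Lu|\le M(|u|+|\nabla u|)$ in a connected open set that vanishes on an open subset is zero [AKS].

**(S2)** Solutions of the inequalities in Theorem 1 satisfy local boundedness and Hölder estimates up to a Lipschitz boundary. Indeed, after flattening, the boundary term has the form $\int_{y_d=0}\gamma u\psi=-\int\gamma(y')\partial_d(u\psi)$ with $\gamma$ bounded. One reflects evenly and applies [GT, Theorems 8.17 and 8.24].

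**(S3)** If $F$ is a compact subset of a connected open set $G$ and $B\subset G$ is a ball, then harmonic functions satisfy $\|u\|_{L^2(F)}\le C\|u\|_{L^2(B)}^\alpha\|u\|_{L^2(G)}^{1-\alpha}$ for some $\alpha>0$. This is the three-ball inequality applied along chains of balls.

**(S4)** Let $u$ be harmonic in the unit half-ball $B^+$ and $C^1$ on its closure. If $|u|+|\nabla u|$ is at most $1$ in $B^+$ and at most $\delta$ on its flat face, then $|u|\le C\delta^\alpha$ on $\frac13B^+$, with $C,\alpha>0$ dimensional [LMNN, Lemma 2].

**(S5)** If $u\not\equiv0$ is harmonic near $\overline B(x,8r)$, then by [DF1] (see [LMNN, Lemma 6])
$$\mathcal H^{d-1}(\{u=0\}\cap B(x,r))\le Cr^{d-1}\Big(1+\log\frac{I(x,8r)}{I(x,4r)}\Big).$$

**(S6)** In the unit ball of $\mathbb R^k$, the zero set of a nonzero polynomial of degree at most $N$ can be covered by $C(k,N)\delta^{1-k}$ balls of radius $\delta$, for every $\delta\in(0,1)$ [W].

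Unless stated otherwise, constants and the symbol $\lesssim$ depend only on $d$.

## 2. Estimates in a thin layer

**Lemma 2.1.** Let $V\in C^1([0,T])$ be real and let $b\in\mathbb R$. Suppose that $U\in H^2(0,T)$ solves $-U''+(V+ib)U=F$, with $U(T)=U'(T)=0$. Then, with norms in $L^2(0,T)$,
$$\|U'\|^2+Tb^2\int s|U|^2\lesssim T^2\|F\|^2+T|U'(0)|^2+T\int|V'||U|^2,\tag{2.1}$$
$$|b|\|U\|^2\le\|F\|\|U\|+|U'(0)||U(0)|.\tag{2.2}$$

*Proof.* Put $J=\operatorname{Im}(U'\bar U)$, $E=|U'|^2-V|U|^2$ and $Q=(U')^2-(V+ib)U^2$. The equation gives
$$J'=b|U|^2-\operatorname{Im}(F\bar U),\qquad E'=2bJ-2\operatorname{Re}(F\bar U')-V'|U|^2,\qquad Q'=-2FU'-V'U^2.$$
Integrating the first identity gives (2.2). The first two together give
$$E(s)=\int_s^T\Big[2(t-s)\big(b^2|U|^2-b\operatorname{Im}(F\bar U)\big)+2\operatorname{Re}(F\bar U')+V'|U|^2\Big]dt.$$
Set
$$Y=b^2\int s|U|^2,\qquad R=\int\big(2|F||U'|+|V'||U|^2+2|b|s|F||U|\big).$$
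Then $E(0)\ge2Y-R$, and $E\le2Y+R$ everywhere. The third identity gives $|Q(0)|\le R$, and hence $E(0)\le2|U'(0)|^2+R$. Therefore $Y\le|U'(0)|^2+R$.

Testing the equation with $\bar U$ gives
$$2\|U'\|^2=\int E+\operatorname{Re}\int F\bar U-\operatorname{Re}\big(U'(0)\bar U(0)\big).$$
Since $\|U\|\le T\|U'\|$ and $|U(0)|\le T^{1/2}\|U'\|$, we obtain
$$\|U'\|^2+TY\lesssim T|U'(0)|^2+T^2\|F\|^2+TR.$$
Finally, $TR\le2T\|F\|\big(\|U'\|+(TY)^{1/2}\big)+T\int|V'||U|^2$. Young's inequality gives (2.1). ∎

For the rest of this section, $0<H\le1$ and $\tau H\ge1$. We write $\|\cdot\|$ for the norm of $L^2(\mathbb R^d_+,|y|^{-2\tau}dy)$, and $|\cdot|_0$ for the corresponding norm on $\{y_d=0\}$. Put
$$\Sigma(e,T)=\{|\log|y||\le e,\ 0\le y_d\le T\},\qquad X(w)=\|\partial_dw\|+\tau\|y_dw\|.$$
If $w\in H^1(\mathbb R^d_+)$ is supported in $\Sigma(1,6H)$, integration of $\partial_d(|y|^{-2\tau}w^2)$ gives
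$$\sup_{t\ge0}\int_{y_d=t}|y|^{-2\tau}w^2\lesssim\|w\|X(w),\qquad\text{and hence}\quad\|w\|\lesssim HX(w).\tag{2.3}$$

**Lemma 2.2.** There is $\varepsilon_0(d)>0$ with the following property. Let $H\le\varepsilon_0$, and let $w\in H^1(\mathbb R^d_+)$ be supported in $\Sigma(\varepsilon_0,6H)$, with $-\Delta w=f$ and $\partial_\nu w=g$. Then
$$X(w)\lesssim H\|f\|+H^{1/2}|g|_0,\qquad \tau\|w\|^2\lesssim\|f\|\|w\|+|g|_0|w|_0.\tag{2.4}$$

*Proof.* Write $y=e^t(\omega\cos s,\sin s)$ with $\omega\in S^{d-2}$. Put $n=(d-2)/2$ and $w=e^{(\tau-n)t}(\cos s)^{-n}v$. The equation becomes
$$-v_{ss}-(\partial_t+\tau)^2v+\sec^2s\,\big(-\Delta_\omega+n(n-1)\big)v=F.$$
Here $|v|$, $|F|$ and the boundary value of $|v_s|$ are comparable to $|y|^{-\tau}$ times $|w|$, $|f|$ and $|g|$, respectively. Also $v=0$ for $s\ge7H$.

Take the Fourier transform in $t$ and expand in eigenfunctions of $-\Delta_\omega$, with eigenvalues $m\ge0$. (If $d=2$, then $m=0$.) Each coefficient satisfies the hypotheses of Lemma 2.1 with
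$$T=8H,\qquad b=-2\tau\xi,\qquad V=\xi^2-\tau^2+(m+n(n-1))\sec^2s.$$
Since $|V'|\lesssim(1+m)s$, summing (2.1) gives
$$\int v_s^2+H\tau^2\int sv_t^2\lesssim H^2\|f\|^2+H|g|_0^2+H\int s(|\nabla_\omega v|^2+v^2).\tag{2.5}$$

Testing the equation with $sv$ and using $\int v^2\lesssim H^2\int v_s^2$ gives
$$\int s|\nabla_\omega v|^2\lesssim\tau^2\int sv^2+H\int v_s^2+H\|f\|^2.$$
Poincaré's inequality in $t$ gives $\int sv^2\le4\varepsilon_0^2\int sv_t^2$. Thus, for small $\varepsilon_0$, (2.5) holds without its last term. Since $|y|\partial_d=\cos s\,\partial_s+\sin s\,\partial_t$, we have
$$X(w)^2\lesssim\int\big(v_s^2+s^2v_t^2+\tau^2s^2v^2\big).$$
As $s\le8H$, the first estimate follows.

Because $v$ is supported in a $t$-interval of length at most $1$, the frequencies $|\xi|\le1$ carry at most a fraction $1/\pi$ of $\int v^2$. Summing (2.2) therefore gives the second estimate. ∎

We next allow the first-order error produced by flattening a Lipschitz graph.

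**Lemma 2.3.** Let $\beta=\beta(y')$ be a measurable vector field with $\beta_d=0$ and $|\beta|\le\theta$. Put $B=I-\beta\otimes e_d-e_d\otimes\beta$. Suppose that $H$ and $\theta\tau H$ are sufficiently small, depending on $d$. Let $w\in H^1(\mathbb R^d_+)$ and $f,G\in L^2$ be supported in $\Sigma(\varepsilon_0/2,4H)$, and suppose that
$$\int B\nabla w\cdot\nabla\psi=\int(f\psi+G\cdot\nabla\psi)\qquad\text{for all }\psi\in H^1(\mathbb R^d_+).$$
Then, with $D=\|f\|+\tau\|G\|$,
$$X(w)+H^{-1}\|w\|+(\tau H)^{-1}\|\nabla w\|\lesssim HD,\qquad\tau\|w\|\lesssim D.$$

*Proof.* Write $X=X(w)$. Testing with $|y|^{-2\tau}w$ gives
$$\|\nabla w\|\lesssim\tau\|w\|+D/\tau\lesssim\tau HX+D/\tau.\tag{2.6}$$

Extend functions evenly across $y_d=0$. Extend vector fields with odd last component and even other components. Let $J$ be a standard radial mollifier at scale $1/\tau$. Put $k=\Gamma-J*\Gamma$, where $\Gamma$ is the fundamental solution of $-\Delta$. Then $-\Delta k=\delta_0-J$ and $|\hat k(\xi)|\lesssim(\tau+|\xi|)^{-2}$. By the mean value property, $k$ is supported in $\overline B_{1/\tau}$. For $F$ supported in $\{1/2<|y|<2\}$ it follows that
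$$\|\nabla J*F\|\lesssim\tau\|F\|,\qquad\|\nabla^ik*F\|\lesssim\tau^{i-2}\|F\|\quad(i=0,1,2).\tag{2.7}$$
Indeed, the unweighted bounds follow from Plancherel's theorem. The weighted bounds follow by splitting $F$ over cubes of side $1/\tau$, on whose triples the weight varies by a bounded factor.

*Step 1: moving the error to the right side.* The function $w^\sharp=w-J*w$ equals $k*\big(f-\operatorname{div}(G+(I-B)\nabla w)\big)$. Hence
$$\|\nabla w^\sharp\|\lesssim D/\tau+\theta\|\nabla w\|\lesssim D/\tau+X.$$
In the term $\int(\beta\cdot\nabla w)\partial_d\psi$, split $w=J*w+w^\sharp$ and integrate the first part by parts in $y_d$. This does not differentiate $\beta$. We obtain
$$\int\nabla w\cdot\nabla\psi=\int(f_1\psi+G_1\cdot\nabla\psi)+\int_{y_d=0}g_1\psi,$$
where
$$f_1=f-\beta\cdot\nabla J*\partial_dw,\qquad G_1=G+\beta\,\partial_dw+(\beta\cdot\nabla w^\sharp)e_d,\qquad g_1=-\beta\cdot\nabla J*w.$$
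By (2.7), Cauchy–Schwarz and (2.3),
$$\|f_1\|+\tau\|G_1\|\lesssim D+\theta\tau X,\qquad |g_1|_0^2\lesssim\theta^2\tau^3\int_{0<y_d<1/\tau}|y|^{-2\tau}w^2\lesssim\theta^2\tau^2\|w\|X.\tag{2.8}$$

*Step 2: removing the divergence term.* Put $z=-k*\operatorname{div}G_1$ and $\tilde w=w-z$. Then $X(z)+\tau\|z\|\lesssim\|G_1\|$. The function $\tilde w$ is supported in $\Sigma(\varepsilon_0,6H)$. Since $z$ is even, $\tilde w$ solves
$$-\Delta\tilde w=f_2:=f_1-\operatorname{div}(J*G_1),\qquad\partial_\nu\tilde w=g_1,$$
and $\|f_2\|\lesssim D+\theta\tau X$. Lemma 2.2, (2.3) and (2.8) give
$$X\le X(\tilde w)+X(z)\lesssim HD+\theta\tau H\,X.$$
Absorbing the last term, we get $X+X(\tilde w)\lesssim HD$. Together with (2.3) and (2.6), this proves the first assertion.

*Step 3: the $L^2$ bound.* We now have $\|f_2\|\lesssim D$ and $\|z\|\lesssim D/\tau^2$. Put $S=\|w\|+\|\tilde w\|$. The second estimate in (2.4), with (2.3) and (2.8), gives
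$$\tau\|\tilde w\|^2\lesssim DS+\theta\tau\,SHD\lesssim DS.$$
Thus $\tau S^2\lesssim DS+D^2/\tau^3$, and so $\tau S\lesssim D$. ∎

## 3. The Carleman estimate

From now on, $\|\cdot\|$ denotes the unweighted $L^2(\Omega)$ norm. In this section
$$\Omega=\{x_d>\varphi(x')\},\qquad\varphi(0)=0,\qquad|\nabla\varphi|\le\theta,\qquad|A-I|+|\nabla A|\le\theta^2\ \text{ in }\Omega\cap B_4.$$
Write $h(x)=x_d-\varphi(x')$ for the height above the boundary.

We choose three dimensional constants in the following order: $C_1$ large, $K$ large, and $\varepsilon$ small. Assume that $0<\theta\le\varepsilon^3/K$ and $\tau\ge1/\theta$. Define
$$\rho=|x-\eta e_d|,\qquad\kappa=C_1\theta^2,\qquad F(\rho)=\tau\Big(-\log\rho+\frac\kappa2\log^2\rho\Big),\qquad\Phi=F(\rho).$$
We need two choices of the shift $\eta$ and of a region $\mathcal U$:

- **Ring:** $\eta=K\theta/\varepsilon^2\le\varepsilon$ and $\mathcal U=\{|\log|x||\le\varepsilon\}$.
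- **Cap:** $\eta=1$ and $\mathcal U=\{1/2\le\rho\le1+\varepsilon^2\}$.

**Theorem 3.1.** In either case, let $w\in H^1(\Omega)$ be supported in $\mathcal U$, with $Lw=f$ and $\partial_\nu w=g$. Then
$$\tau\|e^\Phi w\|+\|e^\Phi\nabla w\|\le C(d)\big(\|e^\Phi f\|+\tau^{1/2}\|e^\Phi g\|_{L^2(\partial\Omega)}\big).$$

Until $K$ is fixed at the end of the proof, implicit constants are independent of $K$ and $\varepsilon$. The layer width is $H=K/(\eta\tau)$. In both cases
$$\eta\tau H=K,\qquad\tau H\ge K,\qquad H\le\theta\tau H\le\varepsilon^2,\qquad\theta\le\varepsilon^2\eta.\tag{3.1}$$
Define
$$\mathcal E(w)=|\partial_dw|+H^{-1}|w|+(\tau H)^{-1}|\nabla w|.$$

We use the coordinates $y=(x',h(x))$, which have Jacobian $1$ and leave $\partial_d$ unchanged. Put
$$\zeta=\eta-\varphi(y'),\qquad\rho_0^2=|y|^2+\zeta^2=\rho^2+2\zeta h,\qquad\Phi_0=F(\rho_0).$$
On $\mathcal U\cap\{0\le h\le4H\}$ we have $\rho=1+O(\varepsilon)$ and $\zeta=\eta(1+O(\varepsilon))$. Hence $\Phi-\Phi_0=\tau\eta h(1+O(\varepsilon))$ there, and so
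$$0.9\,Kh/H\le\Phi-\Phi_0\le1.1\,Kh/H.\tag{3.2}$$

**Lemma 3.2 (inside the layer).** Let $w$ be as in Theorem 3.1 and supported in $\{h\le4H\}$. Put $D=\|e^{\Phi_0}f\|+\tau^{1/2}\|e^{\Phi_0}g\|_{L^2(\partial\Omega)}$. Then
$$\|e^{\Phi_0}\mathcal E(w)\|\lesssim HD,\qquad\tau\|e^{\Phi_0}w\|\lesssim D.$$

*Proof.* With $\beta=(\nabla\varphi,0)$, we have
$$\nabla_y\Phi_0=-\tau(1-\kappa\log\rho_0)\,\frac{y-\zeta\beta}{\rho_0^2}.$$

*Cap case.* On the support, $|y|\lesssim\varepsilon$, so $|\nabla\Phi_0|\lesssim\varepsilon\tau=\varepsilon K/H$. Put $W=e^{\Phi_0}w$. Integration in $x_d$ gives $\|W\|+H^{1/2}\|W\|_{L^2(\partial\Omega)}\lesssim H\|\nabla W\|$. Testing the equation with $e^{2\Phi_0}w$ then gives
$$\|\nabla W\|^2\lesssim(\varepsilon K)^2\|\nabla W\|^2+HD\|\nabla W\|.$$
Thus $\|\nabla W\|\lesssim HD$. Both estimates follow, since $\tau H^2=KH\le1$.

*Ring case.* Put $\tau'=\tau/(1+\eta^2)$, $\Psi=\Phi_0+\tau'\log|y|$ and $\delta=\varepsilon\eta^2$. On the support, $|y|=1+O(\varepsilon)$ and
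$$\frac1{(1+\eta^2)|y|^2}-\frac1{\rho_0^2}=\frac{\zeta^2-\eta^2|y|^2}{(1+\eta^2)|y|^2\rho_0^2}=O(\delta).$$
Also $\kappa+\eta\theta\lesssim\delta$. Therefore $|\nabla\Psi|\lesssim\tau\delta$.

In the coordinates $y$, the coefficient matrix is $\tilde A=B+O(\theta^2)$, with $B$ as in Lemma 2.3. The function $W=e^\Psi w$ satisfies
$$\int\tilde A(\nabla W-W\nabla\Psi)\cdot(\nabla\psi+\psi\nabla\Psi)=-\int e^\Psi f\psi+\int_{y_d=0}\tilde g\psi,$$
where $\tilde g=e^\Psi g\sqrt{1+|\beta|^2}$. Write the boundary term as the volume integral $-\int\tilde g(y')\,\partial_d\big((1-\tau y_d)_+\psi\big)$.

The equation now has the form in Lemma 2.3, with parameter $\tau'$. In the weighted norms of that lemma, its data have size
$$D'\lesssim D+\tau\delta\big(\|\nabla W\|+\tau\|W\|\big).$$
The lemma bounds the last term by $C\delta\tau^2H^2D'=C\varepsilon K^2D'$. Hence $D'\lesssim D$ for small $\varepsilon$. Finally, $e^{\Phi_0}w=|y|^{-\tau'}W$ and $|\nabla\Psi|\lesssim1/H$, so Lemma 2.3 gives both estimates. ∎

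**Lemma 3.3 (away from the boundary).** Let $w\in H^2$ have compact support in $\Omega\cap\mathcal U$, and put $D=\|e^\Phi Lw\|$. Then
$$\|e^\Phi\mathcal E(w)\|_{L^2(h<4H)}\lesssim HD,\qquad\tau\|e^\Phi w\|\lesssim D.$$

*Proof. Step 1: the Rellich multiplier.* Put $v=e^\Phi w$, $z=x-\eta e_d$ and
$$\mu=\frac{Az\cdot z}{\rho^2},\qquad Z=\frac{Az}\mu,\qquad\sigma=\tau(1-\kappa\log\rho),\qquad P=\frac{\sigma^2\mu}{\rho^2}.$$
Then $Z\cdot\nabla\rho=\rho$, and $|\mu-1|+|\nabla\mu|+|Z-z|+|\nabla Z-I|\lesssim\theta^2$. Define $Sv=Lv+Pv$ and $Tv=Z\cdot\nabla v+\frac{d-2}2v$. Since $\nabla\Phi=-\sigma z/\rho^2$,
$$e^\Phi Lw=Sv+2\sigma\mu\rho^{-2}\,Tv+O(\tau\kappa)v.\tag{3.3}$$

Integration by parts gives the following identities, with constants independent of $C_1$:
$$\langle Lv,Tv\rangle=O(\theta^2)\|\nabla v\|^2,\qquad\langle Pv,Tv\rangle=\int\big(\kappa\tau\sigma\mu\rho^{-2}+O(\theta^2\tau^2)\big)v^2,$$
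$$\langle Tv,v\rangle=-(1+O(\theta^2))\|v\|^2,\qquad\langle e^\Phi Lw,v\rangle=\int\big(Pv^2-A\nabla v\cdot\nabla v\big).$$
The last two imply $\|v\|\lesssim\|Tv\|$ and $\|\nabla v\|^2\lesssim\tau^2\|v\|^2+D\|v\|$. We fix $C_1$ so large that the first two then imply $\langle Sv,Tv\rangle\ge-CD\|v\|$. Pairing (3.3) with $Tv$ gives
$$\tau\|Tv\|^2\lesssim D\|Tv\|+\tau\kappa\|Tv\|^2.$$
As $\kappa$ is small, this and (3.3) yield
$$\tau\|v\|+\tau\|Z\cdot\nabla v\|+\|Sv\|\lesssim D.\tag{3.4}$$

*Step 2: a Hardy inequality.* We claim that
$$\tau\|v\|_{L^2(h<6H)}+\|\nabla v\|_{L^2(h<5H)}\lesssim\frac{HD}{H+\eta}.\tag{3.5}$$
If $H\ge\eta/20$, the bound for $v$ follows from (3.4). Otherwise, on $\{h<7H\}$ we have
$$Z\cdot\nabla h=h-\eta+O(\theta)\le-\eta/2.$$
This is the star-shapedness provided by the shift. Let $b=(7H-h)_+$. Integrating $\operatorname{div}(b^2v^2Z)$ and using $\operatorname{div}Z>0$ gives
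$$\eta\int bv^2\le2\int b^2|v||Z\cdot\nabla v|.$$
Hence $\|v\|_{L^2(h<6H)}\lesssim(H/\eta)\|Z\cdot\nabla v\|$, which proves the bound for $v$.

Pairing $Sv$ with $v$ times a squared cutoff in $h$ gives
$$\|\nabla v\|_{L^2(h<5H)}\lesssim\tau\|v\|_{L^2(h<6H)}+D/\tau.$$
Since $1/\tau\le2H/(H+\eta)$, (3.5) follows.

*Step 3: the normal derivative.* We use a Morawetz-type multiplier. Let $a=a(h)=-H^{-2}(5H-h)_+^3$. Then $0\le a'\lesssim1$, $a'\ge3$ for $h<4H$, and
$$H^{-2}a^2+H^2(a'')^2\lesssim a'.$$
Because $\partial_dh=1$, integration by parts gives
$$-\big\langle Sv,\ a\,\partial_dv+\tfrac12a'v\big\rangle=\int(A\nabla v\cdot\nabla h)\big(a'\partial_dv+\tfrac12a''v\big)-\tfrac12\int a\,(\partial_dA)\nabla v\cdot\nabla v+\tfrac12\int a\,(\partial_dP)v^2.$$
Only first derivatives of $h$ occur.

On $\{h<5H\}$ we have $A\nabla v\cdot\nabla h=\partial_dv+O(\theta)|\nabla v|$. There also $|z_d|\lesssim H+\eta$, so $|\partial_dP|\lesssim\tau^2(H+\eta)$. By Young's inequality and (3.4),
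$$\int a'(\partial_dv)^2\lesssim H^2D^2+\int_{h<5H}\Big(\theta^2|\nabla v|^2+H^{-2}v^2+H(H+\eta)\tau^2v^2\Big).$$
The right side is $\lesssim H^2D^2$, by (3.5) and the inequalities $\theta\le\eta$ and $H^{-1}\le\eta\tau$.

Finally, $|\partial_d\Phi|\lesssim\tau(H+\eta)$ in the layer. Therefore
$$e^\Phi\mathcal E(w)\lesssim|\partial_dv|+(H+\eta)(\tau|v|+|\nabla v|)$$
there, and (3.5) completes the proof. ∎

*Proof of Theorem 3.1.* Let $\tilde\varphi$ be a mollification of $\varphi$ at scale $H$. Then $|\tilde\varphi-\varphi|\le\theta H$, $|\nabla\tilde\varphi|\le\theta$ and $|\nabla^2\tilde\varphi|\lesssim\theta/H$. Choose cutoffs $0\le\chi_i\le1$ that are smooth functions of $(x_d-\tilde\varphi)/H$ and satisfy:

- $\chi_1=1$ for $h\le3H$, and $\chi_1=0$ for $h\ge4H$;
- $\chi_2=0$ for $h\le H$, and $\chi_2=1$ for $h\ge2H$.

By (3.1),
$$|[L,\chi_i]w|\lesssim H^{-1}(|\partial_dw|+\theta|\nabla w|)+H^{-2}|w|\lesssim H^{-1}\mathcal E(w).$$

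Let $D$ be the expression in parentheses in the theorem. Let $D_1$ be the size of the data of $\chi_1w$ in Lemma 3.2; its boundary datum is still $g$. Let $D_2$ be the size of the data of $\chi_2w$ in Lemma 3.3; this function is in $H^2$ by interior regularity.

The first commutator is supported in $\{3H\le h\le4H\}$, where $w=\chi_2w$. The second is supported in $\{H\le h\le2H\}$, where $w=\chi_1w$. The two lemmas and (3.2) therefore give
$$D_1\le D+Ce^{-2.7K}D_2,\qquad D_2\le D+Ce^{2.2K}D_1,$$
with $C$ independent of $K$.

Fix $K\ge2$ so that $C^2e^{-K/2}\le1/2$. Then fix $\varepsilon$ small enough for all the preceding steps. It follows that $D_1+D_2\lesssim D$, and so
$$\tau\|e^\Phi w\|\le\tau e^{2.2K}\|e^{\Phi_0}\chi_1w\|+\tau\|e^\Phi\chi_2w\|\lesssim D.$$
The gradient bound follows by testing the equation with $e^{2\Phi}w$ and using the trace inequality
$$\tau^{1/2}\|e^\Phi w\|_{L^2(\partial\Omega)}\lesssim\tau\|e^\Phi w\|+\|e^\Phi\nabla w\|,\tag{3.6}$$
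which comes from integrating $\partial_d(e^{2\Phi}w^2)$. ∎

## 4. An almost monotone frequency

We call $u\not\equiv0$ *$\theta$-admissible in $B_R$* if, within $B_R$, the domain is the region above a $\theta$-Lipschitz graph through $0$, and
$$|A-I|+R|\nabla A|\le\theta^2,\qquad R^2|Lu|\le\theta(|u|+R|\nabla u|),\qquad R|\partial_\nu u|\le\theta|u|.$$
This property is scale invariant. It persists if $R$ decreases or $\theta$ increases. We always assume $\theta\le\theta_0$, where $\theta_0(d)$ is sufficiently small, and we put $\tau_0=1/\theta_0$.

Fix $0<a\le\varepsilon/3$ so that $q=e^{-2a}$ satisfies $q^{k_0}=1/2$ for an integer $k_0$. For $u$ admissible in $B_{4r}$, define
$$\mathcal A(r)=\Omega\cap\{e^{-a}r<|x|<r\},\qquad M(r,\tau)^2=\int_{\mathcal A(r)}|x|^{-2\tau}\big(u^2+|x|^2|\nabla u|^2\big).$$
These quantities are positive by (S1). The function $G_r(\tau)=\log\big(M(qr,\tau)/M(r,\tau)\big)$ satisfies
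$$a\le G_r'(\tau)\le3a.\tag{4.1}$$
We define the **frequency** by
$$N(r)=\min\{\tau\ge\tau_0:G_r(\tau)\ge0\}.$$

We first compare it with $I(r)=I(0,r)$ and $m(r)=M(r,0)$. Let $\chi$ be a cutoff supported in $B_{4r}$. Testing with $\chi^2u$ and using the Friedrichs and trace inequalities gives
$$r^{-1}\|\chi u\|+\|\nabla(\chi u)\|\lesssim\|u\nabla\chi\|.$$
Taking $\nabla\chi$ supported in $\mathcal A(r)$, and then in $B_{2r}\setminus B_r$, gives
$$I(r)\lesssim m(r)\lesssim I(2r).\tag{4.2}$$
By (4.1),
$$\log\frac{m(r)}{m(qr)}\le3aN(r),\qquad\text{and}\qquad\log\frac{m(r)}{m(qr)}\ge aN(r)\ \text{ if }N(r)>\tau_0.\tag{4.3}$$
Consequently
$$N(r)\lesssim1+\log\frac{I(2r)}{I(r/2)},\qquad\log\frac{I(r)}{I(2q^kr)}\le C+3a\sum_{j<k}N(q^jr).\tag{4.4}$$

**Lemma 4.1.** If $u$ is $\theta$-admissible in $B_{4r}$, then $N(qr)\le N(r)+C(1+\theta N(r))$.

*Proof.* We claim that for all $\tau\ge\tau_0$,
$$M(qr,\tau)\le e^{C_2(1+\theta\tau)}\max\{M(r,\tau),M(q^2r,\tau)\}.\tag{4.5}$$
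To prove this, rescale so that $qr=1$. Replacing $\theta$ by $\max(\theta,1/\tau)$, we may assume $\tau\ge1/\theta$.

Take a radial cutoff $\chi$ that equals $1$ between $\mathcal A(q^2r)$ and $\mathcal A(r)$ and drops to zero strictly inside these two annuli. Apply the ring case of Theorem 3.1 to $w=\chi u$. Its data satisfy
$$|f|\lesssim\theta(|w|+|\nabla w|)+(|u|+|\nabla u|)\mathbf 1_{\operatorname{supp}\nabla\chi},\qquad|g|\lesssim\theta|w|+\theta|u|\mathbf 1_{\operatorname{supp}\nabla\chi}.$$
For the second bound we used that the unit normal $\mathbf n$ satisfies $|x\cdot\mathbf n|\lesssim\theta|x|$.

The terms containing $w$ are absorbed using (3.6). To the remaining boundary term we apply (3.6) with a slightly larger cutoff supported in the two annuli. Since $|\Phi+\tau\log|x||\lesssim\theta\tau$, we obtain
$$M(qr,\tau)\le C(1+\theta\tau)e^{C\theta\tau}\big(M(r,\tau)+M(q^2r,\tau)\big).$$
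This proves (4.5).

Now put $s=3C_2(1+\theta N(r))/a$ and $\tau=N(r)+s$. If $\theta_0\le a/(3C_2)$, then
$$G_r(\tau)\ge as>C_2(1+\theta\tau).$$
So the maximum in (4.5) must be $M(q^2r,\tau)$, and $G_{qr}(\tau)\ge-as$. By (4.1), $N(qr)\le\tau+s$. ∎

The additive constant in Lemma 4.1 is not summable over scales. The next lemma removes it, using the gaps in the spectrum of the sphere. A qualitative form of this mechanism appears in [Li, §3].

**Lemma 4.2.** There is $c_0>0$ such that, if $u$ is $\theta$-admissible in $B_{4r}$ and $\theta N(r)\le c_0$, then $N(q^jr)\le N(r)+C$ for every $j\ge1$.

*Proof.* Let $\tau\ge d+2$ with $\tau-d/2\in\mathbb Z+\frac12$. For $w\in H^1(\mathbb R^d)$ compactly supported away from $0$, we have the classical estimate
$$\tau\||y|^{-\tau}w\|+\||y|^{1-\tau}\nabla w\|\lesssim\tau\sup_\psi\int\nabla w\cdot\nabla\psi,\tag{4.6}$$
where the norms are taken over $\mathbb R^d$ and the supremum is over $\tau\||y|^{\tau-2}\psi\|+\||y|^{\tau-1}\nabla\psi\|\le1$.

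To verify it, write $w=|y|^{\tau-d/2}v$, take the Fourier transform in $\log|y|$, and expand in spherical harmonics of degree $k$. The operator $|y|^2\Delta$ becomes multiplication by
$$(z-k)(z+k+d-2),\qquad z=\tau-d/2+i\xi.$$
Since $|z-k|\ge1/2$, this has modulus at least $c(\tau+|\xi|+k)^2/\tau$. Plancherel's theorem gives (4.6).

By even reflection, (4.6) also holds on $\mathbb R^d_+$. Now flatten $\Omega$ by $y=(x',h)$. The coefficient matrix becomes $I+O(\theta)$, so the resulting error in (4.6) is at most $C\theta\tau$ times the left side. If $\theta\tau$ is small, this error is absorbed, and $|y|^{-\tau}\approx|x|^{-\tau}$. Integration in $y_d$ also gives $\||y|^{\tau-3/2}\psi\|_{L^2(y_d=0)}\lesssim\tau^{-1/2}$. Thus, for $Lw=f$ and $\partial_\nu w=g$,
$$\tau\||x|^{-\tau}w\|+\||x|^{1-\tau}\nabla w\|\lesssim\||x|^{2-\tau}f\|+\tau^{1/2}\||x|^{3/2-\tau}g\|_{L^2(\partial\Omega)}.$$

Apply this to $\chi u$, where the radial cutoff $\chi$ drops to zero in $\mathcal A(r)$ and in $\mathcal A(q^{j+1}r)$. Estimate the data as in Lemma 4.1. The trace inequality now says that the left side controls $\tau^{1/2}\||x|^{1/2-\tau}w\|_{L^2(\partial\Omega)}$. We obtain, with $C_3\ge1$ independent of $j$,
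$$M(qr,\tau)+M(q^jr,\tau)\le C_3\big(M(r,\tau)+M(q^{j+1}r,\tau)\big).$$

Choose the least permitted $\tau\ge N(r)+a^{-1}\log C_3$. Then $\theta\tau\lesssim c_0$ is small, and $M(qr,\tau)\ge C_3M(r,\tau)$ by (4.1). Hence $G_{q^jr}(\tau)\ge-\log C_3$. Another application of (4.1) gives $N(q^jr)\le\tau+a^{-1}\log C_3$. ∎

**Theorem 4.3 (almost monotonicity).** If $u$ is $\vartheta_j$-admissible in $B_{4q^jr}$, with $\vartheta_j\le\theta_0$ for $0\le j<k$, then
$$N(q^kr)\le N(r)\exp\Big(C\sum_{j<k}\vartheta_j\Big)+C.$$

*Proof.* As long as $\vartheta_jN(q^jr)>c_0$, Lemma 4.1 gives $N(q^{j+1}r)\le(1+C\vartheta_j)N(q^jr)$. At the first index where this condition fails, if there is one, apply Lemma 4.2. ∎

## 5. Dini domains

In this section constants may depend on the data in Theorem 1.

*Proof of Theorem 1.* Make an affine change of variables so that $x_0=0$, $A(0)=I$, and the tangent plane at $0$ is horizontal. For small $r$, the solution is then $\theta(r)$-admissible in $B_r$, with
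$$\theta(r)=C\big(\omega(Cr)+\sqrt r\big).$$
The Dini condition bounds $\sum_j\theta(4q^jr)$ uniformly.

Let $\mathcal N=1+\log\big(I(x_0,R)/I(x_0,cR)\big)$, computed in the original coordinates. Put $r_1=c_1R$, choosing first $c_1$ and then $c$ sufficiently small. By (4.4), $N(r)\le C\mathcal N$ for $qr_1\le r\le r_1$. Theorem 4.3 extends this bound to all $r\le r_1$.

For any fixed $t>1$, the second inequality in (4.4) now gives $\log(I(tr)/I(r))\le C_t\mathcal N$ whenever $tr\le r_1$. Returning to the original coordinates proves the theorem for $r\le cR$. For $cR\le r\le R/2$ it is immediate.

Iterating the doubling inequality bounds $I(x_0,r)$ below by a positive multiple of a power of $r$. ∎

*Proof of Theorem 3(a).* By Theorem 1 and compactness, there is $N$ such that $I(x,2r)\le2^NI(x,r)$ for all $x\in E$ and all small $r$.

Take $x_i\in E$ and $r_i\to0$. Rescale $u$ about $x_i$ by $r_i$, and normalize its $L^2$ norm in the unit ball. By doubling, Caccioppoli's inequality and (S2), a subsequence converges, after flattening, locally uniformly up to the boundary and locally weakly in $H^1$. The limit is a nonzero solution of a constant-coefficient Neumann problem in a half-space, with growth of order at most $N$.

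After a linear change of variables and even reflection, Liouville's theorem shows that the limit is a polynomial of degree at most $N$. Its restriction to the boundary hyperplane is nonzero, by Cauchy uniqueness.

Limits of zeros are zeros of this restriction. By (S6) and compactness, for every $\delta\in(0,1)$ there is therefore $r_\delta>0$ with the following property. For $x\in E$ and $r\le r_\delta$, the set $E\cap B(x,r)$ is covered by $C\delta^{2-d}$ balls of radius $\delta r$ centered in $E$, where $C$ is independent of $\delta$.

Iteration bounds the upper Minkowski dimension by $d-2+\log C/\log(1/\delta)$. Let $\delta\to0$. ∎

## 6. Nodal sets

In this section $A=I$ and $u$ is harmonic. We first propagate smallness from the interior to the boundary.

**Lemma 6.1.** If $u$ is $\theta_0$-admissible in $B_4$, then for some $\alpha(d)>0$,
$$I(\varepsilon^2/4)\lesssim\|u\|_{L^2(B(e_d,3/4))}^\alpha\,I(4)^{1-\alpha}.$$

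*Proof.* Apply the cap case of Theorem 3.1, with $\theta=\theta_0$, to $\chi(\rho)u$. Take $\chi=1$ on $[0.6,1+\varepsilon^2/2]$, with support in $[1/2,1+\varepsilon^2]$. Absorb the term $\chi\partial_\nu u$ by (3.6).

The weight is $\tau$ times a fixed strictly decreasing function of $\rho$, and $\rho<1+\varepsilon^2/4$ on $B_{\varepsilon^2/4}$. The Caccioppoli and trace inequalities therefore give
$$I(\varepsilon^2/4)\lesssim e^{C\tau}\|u\|_{L^2(B(e_d,3/4))}+e^{-c\tau}I(4)\qquad(\tau\ge\tau_0).$$
After enlarging the constant, this holds for all $\tau\ge0$. Optimize in $\tau$. ∎

We now follow the scheme of [LMNN], with Theorem 4.3 and Lemma 6.1 in place of Dirichlet monotonicity.

Let $\varrho=100d$ and $Q_0=[-\frac12,\frac12]^{d-1}$. For a closed dyadic subcube $Q$ of side $\ell$, define
$$T(Q)=\{x'\in Q,\ 0\le h\le\ell\},\qquad W(Q)=\{x'\in Q,\ \ell/2\le h\le\ell\},$$
$$N(Q)=\sup\{N_x(\varrho\ell):x\in\partial\Omega,\ x'\in Q\}.$$
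Here $N_x$ is the frequency centered at $x$.

**Proposition 6.2.** There are $\theta_*,c>0$, depending only on $d$, such that if $u$ is harmonic and $\theta_*$-admissible in $B_{5\varrho}$, then
$$\mathcal H^{d-1}(\{u=0\}\cap\Omega\cap T(Q_0))\lesssim N(Q_0).$$
Moreover, $\{u=0\}\cap\partial\Omega\cap T(Q_0)$ has upper Minkowski dimension at most $d-1-c$.

*Proof.* Let $x_Q$ be the boundary point over the center of $Q$. Theorem 4.3 and (4.4) give, for each fixed $t\in(0,1]$,
$$I(x_Q,\varrho\ell)\le e^{C_tN(Q)}I(x_Q,t\ell).\tag{6.1}$$

*Step 1: Whitney regions.* Let $z\in W(Q)$. Apply Lemma 6.1 at $x_Q$ and scale $\ell$. Then use (S3) along a chain of boundedly many interior balls of radius comparable to $\ell$. This gives
$$I(x_Q,\varepsilon^2\ell/4)\lesssim I(z,\ell/100)^{\alpha'}I(x_Q,\varrho\ell)^{1-\alpha'}$$
for some $\alpha'(d)>0$. By (6.1), $I(z,\ell/100)\ge e^{-CN(Q)}I(x_Q,\varrho\ell)$. Covering $W(Q)$ by balls of radius $\ell/100$ and applying (S5), we get
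$$\mathcal H^{d-1}(\{u=0\}\cap W(Q))\lesssim N(Q)|Q|.\tag{6.2}$$

*Step 2: large frequency drops somewhere.* We show that there are $j$ and $N_0$ such that, for small $\theta_*$, every $Q$ with $N(Q)\ge N_0$ has a descendant $Q'$, $j$ generations below it, with $N(Q')\le N(Q)/2$.

Given $j\ge4$, put $\delta=2^{-j(d-1)}/8$. By Theorem 4.3, if $N_0>4\tau_0$ is large and $\theta_*$ is small, depending on $j$, then
$$N_x(q^kr)\le(1+\delta)N_x(r)+\delta N_0\qquad(0\le k\le k_0j).\tag{6.3}$$

Normalize so that $\ell=1$, $x_Q=0$ and $I(0,\varrho)=1$. Write $N=N(Q)$, and suppose that the assertion fails. Over each $Q'$ there is then a boundary point $x$ with $N_x(\varrho2^{-j})>N/2$. By (6.3), $N_x(q^k\varrho)\ge N/4$ for $0\le k\le k_0j$.

Applying (4.2) and (4.3) between the radii $\varrho/4$ and $\varrho2^{-j}$ gives $I(x,\varrho2^{-j})\lesssim e^{-cjN}$. By (S2),
$$|u|\lesssim2^{Cj}e^{-cjN}\quad\text{on }\{\operatorname{dist}(x',Q)\le2^{-j},\ 0\le h\le3\cdot2^{-j}\}.\tag{6.4}$$

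For small $\theta_*$, we have $|\varphi|\le2^{-j-1}$ on $|x'|\le d$. Let $B^+$ be the upper half of $B(2^{-j}e_d,1/2)$. By (S2) and interior gradient estimates, $|u|+|\nabla u|\lesssim2^j$ in $B^+$. On its flat face, $|u|+|\nabla u|\lesssim2^{Cj}e^{-cjN}$ by (6.4).

The set $\Omega\cap B_{1/8}$ is covered by $\frac13B^+$ and the strip in (6.4). Thus (S4) and (6.1) give
$$e^{-C'N}\le I(0,1/8)\lesssim2^{Cj}e^{-c'jN},$$
with dimensional constants. This is impossible if we fix $j\ge2C'/c'$ and then take $N_0$ large.

Combining this drop with (6.3), and summing over the descendants $j$ generations below $Q$, we obtain
$$\sum_{Q'}N(Q')|Q'|\le\big[(1+2\delta)(1-8\delta)+4\delta\big]N(Q)|Q|\le(1-2\delta)N(Q)|Q|.\tag{6.5}$$

*Step 3: bounded frequency gives a zero-free box.* Call $Q$ *active* if $u$ has a zero in $T(Q)$. For each $N_1$ there is $j'$ such that, for small $\theta_*$, every $Q$ with $N(Q)\le N_1$ has an inactive descendant $j'$ generations below it.

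Otherwise, take counterexamples with $\theta_*\to0$ and $j'\to\infty$, normalized as in Step 2. By (6.1), Caccioppoli's inequality and (S2), the flattened functions have a nonzero subsequential limit, locally uniformly up to the flat boundary. The limit is harmonic and has zero Neumann data. It vanishes on $Q_0\times\{0\}$, because all the small cubes are active. This contradicts Cauchy uniqueness.

*Step 4: summation.* Descend from $Q_0$ in steps of $j$ generations, stopping at the first cube with $N(Q)<N_0$. Let $\mathcal F_k$ be the cubes of generation $kj$ not contained in a stopping cube. By (6.5),
$$\sum_{Q\in\mathcal F_k}N(Q)|Q|\le(1-2\delta)^kN(Q_0).\tag{6.6}$$
The intermediate generations are controlled by (6.3).

Take $\theta_*N_0\le c_0$. By Lemma 4.2, every descendant of a stopping cube $S$ has frequency at most $N_1=N_0+C$. Descendants of inactive cubes are inactive. By Step 3, the active cubes $kj'$ generations below $S$ therefore have total measure at most
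$$(1-2^{-j'(d-1)})^k|S|.\tag{6.7}$$

The stopping cubes have disjoint interiors, and $N(Q_0)\ge1$. Summing (6.6) and (6.7) gives
$$\sum_{Q\text{ active}}N(Q)|Q|\lesssim N(Q_0).$$
The regions $W(Q)$ cover $\Omega\cap T(Q_0)$, so (6.2) proves the first assertion.

For the second, divide the active cubes of generation $k$ according to whether they lie in a stopping cube of generation at most $k/2$. Apply (6.7) to those that do and (6.6) to the others. Their total measure is $\lesssim N(Q_0)2^{-ck}$. Hence there are at most $CN(Q_0)2^{k(d-1-c)}$ of them, and their boxes cover the boundary zero set. ∎

*Proof of Theorem 3(b).* At a sufficiently small scale, $u$ is $\theta_*$-admissible about every point of $E$. Cover $E$ by finitely many rescaled boxes $T(Q_0)$ and apply Proposition 6.2. ∎

*Proof of Theorem 2.* Here constants may depend on $\Omega$ and $\|\gamma\|_\infty$. Take $\theta_n=\theta_*(n+1)$ and normalize $\|u\|_{L^2(\Omega)}=1$. The function
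$$U(x,t)=e^{\sqrt\lambda\,t}u(x)$$
is harmonic in $\Omega\times\mathbb R$ and satisfies $|\partial_\nu U|\le\|\gamma\|_\infty|U|$. It is therefore $\theta_*$-admissible about every boundary point at a fixed scale independent of $\lambda$. On any fixed bounded range of $t$, its $L^2$ norm is at most $e^{C(1+\sqrt\lambda)}$.

Fix a ball $B\Subset\Omega\times\mathbb R$. Cover $\overline\Omega\times[0,1]$ by finitely many interior balls and small boundary balls to which Lemma 6.1 applies. That lemma and (S3) give
$$1\le\|U\|_{L^2(\Omega\times(0,1))}\le e^{C(1+\sqrt\lambda)}\|U\|_{L^2(B)}^\alpha,$$
where $C$ and $\alpha>0$ may also depend on $B$.

For fixed $r$, every ball of radius $r$ centered in $\overline\Omega\times[-2,2]$ contains one of finitely many such balls $B$. Consequently, the logarithmic ratios in (4.4) and (S5), at fixed radii, are at most $C(1+\sqrt\lambda)$.

Now cover $\overline\Omega\times[0,1]$ by finitely many fixed rescaled boxes $T(Q_0)$ and interior balls. Proposition 6.2 and (S5) give
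$$\mathcal H^n\big(\{U=0\}\cap(\Omega\times(0,1))\big)\le C(1+\sqrt\lambda).$$
This set is $(\{u=0\}\cap\Omega)\times(0,1)$, which proves the theorem. ∎
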